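\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Pseudospectral shattering by discrete and heavy tailed noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gap}{gap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
Let the entries of an $n\times n$ matrix $\Gamma$ be independent copies of a non-constant real or complex random variable having a finite moment of some positive order. Random signs are the basic example. We show that for every complex matrix $M$ with $\|M\|\le 1$ and every $\gamma\in[n^{-a},1]$, with high probability the minimal eigenvalue gap and the eigenvector condition number satisfy
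$$
 \gap(M+\gamma\Gamma)\ge n^{-K}\quad\mbox{ and }\quad \kappa_V(M+\gamma\Gamma)\le n^{K},
$$
where $K$ does not depend on $n$ or $M$. Such pseudospectral shattering was known for noise with a bounded density and for sparse Gaussian noise. The case of general subgaussian noise was left open in \cite{SSZ}.
\end{abstract}

\noindent
{\small {\bf AMS 2020 Classification:} primary: 60B20, 15B52, secondary: 65F15, 11P70.}

\section{Introduction}

Throughout the paper $\Gamma=\{\xi_{ij}\}_{1\le i,j\le n}$ is a matrix of independent copies of a real or complex random variable $\xi$. Our only assumption is that
\begin{equation}\label{H}
 \xi \mbox{ is not almost surely constant and } \E|\xi|^p<\infty \mbox{ for some } p\in(0,1].
\end{equation}
We study the stability of the eigenvalue problem for $M+\Gamma$, where $M$ is an arbitrary complex matrix of polynomial norm. For an eigenvalue $\mu$ of a matrix $Z$, let $g(\mu)$ be its distance to the other eigenvalues and let $\kappa(\mu)$ be the norm of its spectral projection. For a multiple eigenvalue we set $g(\mu)=0$ and $\kappa(\mu)=\infty$. Put
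$$
 \gap(Z)=\min_\mu g(\mu),\qquad \kappa_V(Z)=\inf\{\|W\|\,\|W^{-1}\| \, : \, W^{-1}ZW \mbox{ is diagonal}\}.
$$

The idea of reducing $\kappa_V$ by a small perturbation goes back to Davies \cite{Dav}. It was shown in \cite{BKMS, BGKS1} that polynomially small complex Gaussian noise makes both $\kappa_V$ and $1/\gap$ polynomial in $n$. This effect is called {\it pseudospectral shattering}, and it underlies the diagonalization algorithm of \cite{BGKS1}. It was extended to real matrices with real noise of bounded density in \cite{BGKS2, JSS1} (see \cite{EJ} for sharper bounds), and to sparse complex Gaussian noise in \cite{SSZ}. Recently Colbrook \cite{Col} gave a deterministic algorithm which constructs a shattering perturbation adapted to the given matrix.

All these probabilistic results rely on a density. For discrete entries, the gap estimates known to us concern $M=0$ and adjacency matrices of random directed graphs \cite{Ge, LO}. Shah, Srivastava and Zeng discuss general subgaussian noise in the last remark of the introduction of \cite{SSZ}. They observe that a polynomial bound on the gap would give one on $\kappa_V$, and they leave the bound on the gap open. The obstacle is that one needs lower tail estimates for the two smallest singular values of $M+\Gamma-z$ with sufficiently high powers of $\eps$. For $\|M\|\le n^a$, the estimates of Tao and Vu \cite{TV1, TV2} give a power which tends to zero as $a$ grows. The linear estimate of \cite{JSS2} requires a real shift with a proportion of its singular values of size $O(\sqrt n)$, so it does not apply to small noise.

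We solve this problem under assumption (\ref{H}) alone. In particular, the noise may be real while $M$ is complex. The main result is the following tail bound.

\begin{theorem}\label{main}
For every $a\ge1$ there is $K=K(a,p)$ such that the following holds for $n\ge n_0(a,p,\xi)$. If $M$ is a complex $n\times n$ matrix with $\|M\|\le n^a$, then for every $t>0$ the probability that $M+\Gamma$ has an eigenvalue $\mu$ with
$$
 |\mu|\le n^a\quad\mbox{ and }\quad \min\{g(\mu),\,1/\kappa(\mu)\}\le t
$$
is at most $n^Kt^{1/K}+\exp(-n^{1/11})$.
\end{theorem}

Thus, for bounded $\xi$, the spectrum of $M+\Gamma$ is simple with probability at least $1-\exp(-n^{1/11})$. Shattering is a direct consequence.

\begin{theorem}\label{shatter}
For all $a,b\ge1$ there is $K=K(a,b,p)$ such that the following holds for $n\ge n_0(a,b,p,\xi)$. If $M$ is a complex $n\times n$ matrix with $\|M\|\le1$ and $n^{-a}\le\gamma\le1$, then with probability at least $1-n^{-b}$,
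$$
 \gap(M+\gamma\Gamma)\ge n^{-K}\quad\mbox{ and }\quad \kappa_V(M+\gamma\Gamma)\le n^{K}.
$$
\end{theorem}

For random signs, Theorem~\ref{main} needs both a restriction on $\|M\|$ and an additive term. Indeed, let $M=\mathrm{diag}(0,0,L,\dots,L)$ and $L\to\infty$. Then two eigenvalues of $M+\Gamma$ tend to those of the upper left $2\times2$ block of $\Gamma$, which coincide with probability $1/4$. For $M=0$ the first three rows agree with probability $4^{-n}$. We do not claim that our exponents are optimal. The value of $K$ comes from a Freiman type theorem and is large.

The proof starts from the method by which Gu\'edon, Litvak and Tatarko \cite{GLT}, building on Rebrova and Tikhomirov \cite{RT}, removed the operator norm from the net argument for an arbitrary set of vectors. Cubes are replaced by thin boxes $DB_\infty^n$, where $D$ is a random diagonal contraction whose determinant is not too small. We use this method in an integrated form and, as in \cite{Liv}, measure the contracted matrix in the Hilbert--Schmidt norm. This is why Theorem~\ref{main} contains no term of the form $\pp(\|\Gamma\|>n^K)$, which under (\ref{H}) may be only polynomially small.

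We apply the method to the set of frequencies at which the characteristic function of $\sum_j\xi_jx_j$ is not negligible, where $x$ is annihilated by $n-2$ rows of $M+\Gamma$. Such level sets, their dual sets and Freiman's theorem appear in the Littlewood--Offord theory of \cite{Hal, TV1, NV}, and containers obtained by random sampling appear in \cite{CMMM}. Here the thin boxes show that the doubling constant of a level set is bounded {\it independently of the scale}. Hence the scales split into a bounded number of ranges, in each of which the level set grows like a set of dimension $0$, $1$ or $2$. We then bound the growth over each range. The main difficulty is dimension $1$ for real noise, which we treat by averaging over a second thin box in the imaginary directions (Lemma~\ref{flat}). The passage from singular values to eigenvalues in Section~\ref{sec-eig} follows the scheme of \cite{BGKS2, JSS1, SSZ}.

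\section{Notations}

We write $\DD$ for the closed unit disc in $\CC$ and $B_\infty^n$ for the open unit polydisc in $\CC^n$. The symbol $|E|$ stands for cardinality if $E$ is finite and for Lebesgue measure otherwise. For $J\subset[n]=\{1,\dots,n\}$, the vector $x_J$ is the coordinate projection of $x$. Unit vectors are Euclidean unit vectors in $\CC^n$. The singular values of $Z$ are $s_1(Z)\ge s_2(Z)\ge\dots$, and $\im Z$ is the {\it entrywise} imaginary part. The numbers $1,2,4,\dots$ are called dyadic.

The letters $c,C$ denote positive constants depending only on $\xi$ and $p$, while $K$ depends only on $a$ and $p$. Their values may change from line to line. We always assume that $n$ is large in terms of $a,p,\xi$. An event holds {\it with overwhelming probability} if its complement lies in an event of probability at most $C\exp(-p\sqrt n)$. We fix
$$
 \lam=n^{a+2/p}\ge n^3,\qquad \alpha=n^{1/10},\qquad \beta=\alpha^3,\qquad T_*=e^{\alpha}.
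$$

Replacing $\xi$ by $w_0+w_1\xi$ with $w_1\ne0$ amounts to rescaling the matrix and adding to $M$ a matrix of norm $O(n)$. In Theorem~\ref{main} this only affects the values of $a$ and $K$. So we may assume that $\xi$ is either {\it real}, or {\it planar}, that is, not supported on any line in $\CC$. Let $\xi'$ be an independent copy of $\xi$. After rescaling, there is $c_0>0$ such that
$$
 p_0:=\pp(c_0\le|\xi-\xi'|\le1)>0 .
$$
Let $\zeta$ have the law of $\xi-\xi'$ conditioned on this event. In the planar case the support of $\xi-\xi'$ contains two points independent over $\RR$, so we can also arrange that $\zeta$ is not supported on a line through $0$. Define
$$
 q(s)=\big(\E\sin^2\re(\zeta s)\big)^{1/2},\qquad s\in\CC .
$$
This function is even and subadditive, and $q(s)\le\min\{1,|s|\}$. Since $|\E e^{2\ii\re(\xi s)}|^2=1-2\E\sin^2\re((\xi-\xi')s)$, we have
\begin{equation}\label{char}
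 |\E e^{2\ii\re(\xi s)}|\le e^{-p_0q(s)^2}.
\end{equation}
In the real case $q(s)\le|\re s|$, and we set $\eta=1/8$. In the planar case we choose $\eta\in(0,1/8]$ such that
\begin{equation}\label{planar}
 q(s)\ge8\eta|s|\quad\mbox{ for } |s|\le1 .
\end{equation}

For $x\in\CC^n$ and $\theta\in\CC$ put
$$
 \psi_x(\theta)=\Big(\sum_{j=1}^n q(\theta x_j)^2\Big)^{1/2},\qquad
 S_x(u,T)=\{\theta\in T\DD \,:\, \psi_x(\theta)\le u\},
$$
$$
 V_x(u,T)=|S_x(u,T)|,\qquad V_x(T)=V_x(\alpha,T).
$$
The function $\psi_x$ is even and subadditive, and $|\psi_x(\theta)-\psi_y(\theta)|\le|\theta|\,\|x-y\|_2$. If $\|x\|_2\le1$, then $\psi_x$ is $1$-Lipschitz and $\pi\le V_x(T)\le\pi T^2$ for $T\ge1$.

In Sections~\ref{sec-cont} and~\ref{sec-null}, $M$ is a fixed complex matrix with $\|M\|\le n^a$, $N=n-2$, and $B$ is the $N\times n$ matrix formed by $N$ prescribed rows of $M+\Gamma$.

\section{Construction of deterministic containers}\label{sec-cont}

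A set $\Theta\subset S_x(\beta,T_*^2)$ with at most $2n^{1/8}$ elements will be called {\it admissible} for the unit vector $x$. Most coordinates of $x$ then lie in
$$
 Y(\Theta)=\{s\in3\DD \,:\, q(\theta s)\le\eta \mbox{ for all }\theta\in\Theta\}.
$$
The result of this section says that for a null vector of $B$ this set cannot have small area.

\begin{theorem}\label{master}
There is $c_1>0$, depending only on $\xi$ and $p$, such that with overwhelming probability the following holds. For every unit $x\in\ker B$, every $1\le T\le T_*$ and every $\Theta\subset\lam T\DD$ admissible for $x$,
$$
 |Y(\Theta)|\ge\frac{c_1}{\lam^2V_x(T)} .
$$
\end{theorem}

\subsection{Thin boxes}

Let $D$ be the diagonal matrix with entries $d_j=\min\{1,\lam/\|Be_j\|_2\}$, and let
$$
 \Omega_0=\{\det D\ge e^{-\sqrt n}\}.
$$
The next lemma plays the role of the net of \cite[Theorem~3.1]{GLT}.

\begin{lemma}\label{box}
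The event $\Omega_0$ holds with overwhelming probability. For every non-random $\cX\subset\CC^n$ and all $\tau,T>0$,
$$
 \pp\big(\Omega_0,\ \cX\cap\ker B\ne\emptyset\big)\le
 \frac{e^{2\sqrt n+n(\tau\lam T)^2}}{(\pi\tau^2)^n}\;
 \E\,{\bf 1}_{\Omega_0}\int_{\cX+\tau B_\infty^n}e^{-T^2\|By\|_2^2}\,dy .
$$
\end{lemma}

\begin{proof}
Since $p\le1$, we have $\E\|Be_j\|_2^p\le n^{ap}+n\E|\xi|^p\le\lam^p/n$. The columns are independent, so $\E(\det D)^{-p}\le(1+1/n)^n\le e$. Markov's inequality gives the first claim.

Suppose that $\Omega_0$ holds and $x\in\cX\cap\ker B$. The box $x+\tau DB_\infty^n$ lies in $\cX+\tau B_\infty^n$ and has volume at least $(\pi\tau^2)^ne^{-2\sqrt n}$. The mean of $\|By\|_2^2$ over this box equals $(\tau^2/2)\sum_jd_j^2\|Be_j\|_2^2\le n\tau^2\lam^2$. By Jensen's inequality, the integral in the statement is at least $(\pi\tau^2)^n\exp(-2\sqrt n-n(\tau\lam T)^2)$. Apply Markov's inequality again.
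\end{proof}

\subsection{Auxiliary statements}

There is a bounded function $\phi$ supported in $\DD$ such that
\begin{equation}\label{kernel}
 e^{-T^2|w|^2}\le T^{-2}\int_\CC\phi(\theta/T)\,e^{2\ii\re(\theta w)}\,d\theta\qquad(w\in\CC,\ T>0).
\end{equation}
Indeed, take a large multiple of $({\bf 1}_{\DD/2}*{\bf 1}_{\DD/2})(\theta)\,e^{-2|\theta|^2}$. For $T=1$ the right hand side is the convolution of $e^{-|w|^2/2}$ with a non-zero non-negative function, and $e^{-|w-w'|^2/2}\ge e^{-|w|^2}e^{-|w'|^2}$. This gives the following form of Esseen's inequality, in which $\xi_1,\dots,\xi_n$ are independent copies of $\xi$.

\begin{lemma}\label{esseen}
Let $x$ be a unit vector, $1\le T\le T_*$ and $\|y-x\|_2\le1/T$. Then for every $w\in\CC$,
$$
 \E\exp\Big(-T^2\big|w+\sum_j\xi_jy_j\big|^2\Big)\le C\,V_x(T)/T^2 .
$$
\end{lemma}

\begin{proof}
By (\ref{kernel}) and (\ref{char}), the left hand side is at most $CT^{-2}\int_{T\DD}e^{-p_0\psi_y(\theta)^2}d\theta$. On $T\DD\setminus S_x(\alpha,T)$ we have $\psi_y\ge\alpha-1$. So the integral is at most $V_x(T)+\pi T_*^2e^{-c\alpha^2}\le2V_x(T)$.
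\end{proof}

\begin{lemma}\label{cont}
There is a non-random family of at most $3^n$ compact subsets of $\CC^n$, called containers, with the following property. Let $\Theta$ be admissible for a unit vector $x$ and let $v\ge\max\{|Y(\Theta)|,T_*^{-3}\}$. Then some container $\cW$ has $|\cW|\le(2v)^n$ and contains all points $x+h$ such that
$$
 \|h\|_\infty\le2\quad\mbox{ and }\quad q(\theta h_j)\le\eta/2\ \mbox{ for all }\theta\in\Theta,\ j\le n .
$$
\end{lemma}

\begin{proof}
Let $F$ be the set of $j$ such that $q(\theta x_j)>\eta/8$ for some $\theta\in\Theta$. Then $|F|\le64|\Theta|\beta^2/\eta^2\le n^{3/4}$. Round each point of $\Theta$ to a nearest point of $(\eta/24)\ZZ[\ii]$, and call the resulting set $\Theta'$. For $|s|\le3$ the rounding changes $q(\theta s)$ by at most $\eta/8$. Set
$$
 \cW=\{y\in(3\DD)^n \,:\, q(\theta'y_j)\le3\eta/4\ \mbox{ for all }\theta'\in\Theta',\ j\notin F\}.
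$$
By subadditivity, $\cW$ contains the required points. For $j\notin F$ its $j$-th factor lies in $Y(\Theta)$. Hence $|\cW|\le v^n(9\pi T_*^3)^{|F|}\le(2v)^n$. Finally, $\cW$ is determined by $(F,\Theta')$, and there are at most $2^n(CT_*^4)^{2n^{1/8}}\le3^n$ such pairs.
\end{proof}

The last lemma of this subsection will supply admissible sets.

\begin{lemma}\label{sample}
Let $1\le T\le T_*^2$ and let $X\subset T\DD$ have positive area. Then there is $\Theta\subset X$ with at most $n^{1/8}$ elements such that
$$
 \big|Y(\Theta)+(8T)^{-1}\DD\big|\le C/|X| .
$$
\end{lemma}

\begin{proof}
Let $\theta$ be uniformly distributed in $X$ and let $f(w)=\E e^{2\ii\re(\theta w)}$. By Plancherel's theorem, $\int|f|^2=\pi^2/|X|$. Let $Y_0$ be the set of $s$ with $\pp(q(\theta s)\le1/4)\ge7/8$. For $s\in Y_0$,
$$
 \E_\zeta\re f(\zeta s)=1-2\,\E_\theta\, q(\theta s)^2\ge1/2 .
$$
As $|\zeta|\ge c_0$, we get $|Y_0|\le4\,\E_\zeta\int|f(\zeta s)|^2ds\le C/|X|$.

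Let $\Theta$ consist of $r=\lfloor n^{1/8}\rfloor$ independent copies of $\theta$. The set in the statement lies in $\{s\in4\DD:\max_{\theta\in\Theta}q(\theta s)\le1/4\}$. The expected area of the latter set is at most $|Y_0|+16\pi(7/8)^r$. This is at most $C/|X|$, because $|X|\le\pi e^{4\alpha}$.
\end{proof}

\subsection{Proof of Theorem~\ref{master}}

Suppose that the inequality fails for some $x,T,\Theta$. Round $T$ down to a dyadic number. The inequality still fails, and now $\Theta\subset2\lam T\DD$. Let $V$ be dyadic with $V/2<V_x(T)\le V$, and let $\tau=\eta/(4\lam T)$. By Lemma~\ref{cont} there is a container $\cW$ with
$$
 x+\tau B_\infty^n\subset\cW\quad\mbox{ and }\quad|\cW|\le\big(4c_1/(\lam^2V)\big)^n .
$$
There are at most $4^n$ such triples $(T,V,\cW)$. Fix one, and let $\cX$ be the set of unit vectors $x$ with $V_x(T)\le V$ and $x+\tau B_\infty^n\subset\cW$. The rows of $B$ are independent, so Lemmas~\ref{box} and~\ref{esseen} give
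$$
 \pp(\Omega_0,\ \cX\cap\ker B\ne\emptyset)\le(C\lam^2T^2)^n\,|\cW|\,(CV/T^2)^{n-2}\le(C'c_1)^n .
$$
Here we used $T^4\le2^n$, and $C'$ does not depend on $c_1$. Take $c_1=1/(8C')$ and sum over the triples. \qed

\section{Geometry of null vectors}\label{sec-null}

Let $0<\sigma\le1$. We say that $(M,\xi)$ is {\it $\sigma$-nondegenerate} if either $\xi$ is planar, or $\xi$ is real and
\begin{equation}\label{nondeg}
 s_{\lceil n/2\rceil}(\im M)\ge\sigma .
\end{equation}

\begin{theorem}\label{null}
With overwhelming probability every unit $x\in\ker B$ satisfies
$$
 V_x(T)\le n^KT\quad\mbox{ for all }1\le T\le T_* .
$$
If $(M,\xi)$ is $\sigma$-nondegenerate, then with overwhelming probability every such $x$ also satisfies $V_x(T_*)\le(n/\sigma)^K$.
\end{theorem}

\subsection{Growth of level sets}

\begin{lemma}\label{spread}
With overwhelming probability every unit $x\in\ker B$ satisfies $\max_{|\theta|\le\lam^2}\psi_x(\theta)\ge\beta$.
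\end{lemma}

\begin{proof}
Let $\cX$ be the set of unit vectors violating this bound. If $|x_j|\ge\lam^{-2}$, then the mean of $q(\theta x_j)^2$ over $\theta\in\lam^2\DD$ is at least $c$, since $|\zeta|\ge c_0$. So a vector in $\cX$ has at most $C\beta^2\le k:=\lfloor n^{3/4}\rfloor$ such coordinates. With $\tau=\lam^{-3/2}$ we obtain
$$
 |\cX+\tau B_\infty^n|\le\binom nk(4\pi)^k\big(\pi(\tau+\lam^{-2})^2\big)^{n-k}\le e^{o(n)}(\pi\tau^2)^n .
$$
Every $y\in\cX+\tau B_\infty^n$ has $1/2\le\|y\|_2\le2$. For $|\theta|\le1/2$ this gives
$$
 1\ge\psi_y(\theta)^2\ge\tfrac12\sum_j\E\big(\re(\zeta\theta y_j)\big)^2,
$$
and the mean of the right hand side over $\theta\in\DD/2$ is at least $c$. Using (\ref{char}) and the identity $e^{-|w|^2}=\pi^{-1}\int e^{-|\theta|^2+2\ii\re(\theta w)}d\theta$, we get
$$
 \E e^{-\|By\|_2^2}\le\Big(\frac1\pi\int_\CC e^{-|\theta|^2-p_0\psi_y(\theta)^2}d\theta\Big)^N\le(1-c)^N .
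$$
It remains to apply Lemma~\ref{box} with $T=1$.
\end{proof}

Put $\nu=\ln\alpha/\ln\lam$. This number depends only on $a$ and $p$.

\begin{lemma}\label{growth}
With overwhelming probability every unit $x\in\ker B$ satisfies
\begin{align}
 V_x(\beta,\lam T)&\le C\lam^2\,V_x(T) &&\mbox{for }1\le T\le T_*,\label{A}\\
 V_x(t_2)&\le\lam^7(t_2/t_1)^{2-\nu}\,V_x(t_1) &&\mbox{for }1\le t_1\le t_2\le T_* .\label{B}
\end{align}
\end{lemma}

\begin{proof}
Lemma~\ref{sample}, applied to $X=S_x(\beta,\lam T)$, gives an admissible $\Theta\subset\lam T\DD$ with $|Y(\Theta)|\le C/V_x(\beta,\lam T)$. So (\ref{A}) follows from Theorem~\ref{master}.

Let $L=\lam/2$ and $2\lam\le T\le T_*$. By Lemma~\ref{spread} and continuity, for each integer $0\le l\le\alpha^2/4$ there is $\theta_l\in LT\DD$ with $\psi_x(\theta_l)=3l\alpha$. On $\theta_l+S_x(\alpha,LT)$ we have $|\psi_x-3l\alpha|\le\alpha$. Hence these translates are disjoint subsets of $S_x(\beta,\lam T)$, and (\ref{A}) gives
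$$
 V_x(LT)\le C\lam^2\alpha^{-2}V_x(T)\le L^{2-\nu}V_x(T).
$$
Iterate this along $t_1,Lt_1,L^2t_1,\dots$ until $t_2$ is reached, using (\ref{A}) for the first two steps. These steps cost at most $C\lam^4$, and overshooting $t_2$ costs at most $\lam^2$. This proves (\ref{B}).
\end{proof}

\subsection{Decomposition of the scales}

We need two classical facts. The first is the Freiman--Ruzsa theorem in the following form (\cite{Ruz, Ch}, see \cite[Chapter~5]{TVbook}).

\smallskip
{\it Let $X\subset\ZZ[\ii]$ be finite and non-empty, with $|X+X|\le L|X|$. Then $X+X-X-X$ contains a set $P=\varphi(\cB\cap\ZZ^r)$ with $r\le r(L)$ and $|P|\ge c(L)|X|$. Here $\cB=\prod_{l\le r}[-N_l,N_l]$, the map $\varphi:\RR^r\to\CC$ is linear and injective on $\cB\cap\ZZ^r$, and $r(L),c(L)>0$ depend only on $L$.}
\smallskip

\noindent
Under the same assumption $|X+X+X-X-X|\le L^5|X|$, by the Pl\"unnecke--Ruzsa inequality. The second fact combines theorems of van der Corput and Blichfeldt (see \cite{GL}).

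\smallskip
{\it Let $\Lambda$ be a lattice of full rank in a space $H$ of dimension at most $r$. If $Q\subset H$ is a symmetric convex body and $Q\cap\Lambda$ spans $H$, then $|Q\cap\Lambda|$ and $\mathrm{vol}_H(Q)/\det\Lambda$ agree up to a factor depending only on $r$.}

\begin{lemma}\label{scales}
There is $K_0=K_0(a,p)\ge1$ with the following property. Let a unit vector $x$ satisfy (\ref{A}). Then there are a finite set $P\subset\ZZ[\ii]$ on which $\psi_x\le4\alpha^2$ and a partition of $[1,T_*]$ into at most $K_0$ intervals such that the sets $P_t=P\cap4t\DD$ satisfy the following.

\smallskip\noindent
(i) For $1\le t\le T_*$, the set $S_x(\alpha,t)$ is covered by $K_0$ translates of $P_t+\DD$, and
$$
 V_x(t)/(\pi K_0)\le|P_t|\le C\lam^2V_x(t).
$$
(ii) Each interval has a type $d\in\{0,1,2\}$ such that for all $t_1\le t_2$ in it,
$$
 K_0^{-1}(t_2/t_1)^d\le|P_{t_2}|/|P_{t_1}|\le K_0(t_2/t_1)^d .
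$$
(iii) For each interval of type $1$ there is $\omega\in\CC$, $|\omega|=1$, such that $|\im(\bar\omega\theta)|\le t_1$ for all $t_1\le t_2$ in the interval and all $\theta\in P_{t_2}$.
\end{lemma}

\begin{proof}
Let $X_l=\ZZ[\ii]\cap S_x(2^l\alpha,2^lT_*)$ and $l_0=\lfloor\log_2\alpha\rfloor$. Then $X_l+X_l\subset X_{l+1}$. Comparing lattice points with the unit squares around them and using (\ref{A}), we get
$$
 |X_{l_0+1}|\le V_x(\beta,\lam T_*)\le\lam^3V_x(T_*)\le\lam^3|X_1| .
$$
So for some $1\le l\le l_0$ the set $X=X_l$ satisfies $|X+X|\le\lam^{3/l_0}|X|\le K|X|$. Take $P=\varphi(\cB\cap\ZZ^r)$ from the Freiman--Ruzsa theorem. Then $r\le K$, $|X+P|\le K|P|$, and $\psi_x\le4\alpha^2$ on $P$.

A maximal disjoint family of translates $\theta+P$, $\theta\in X$, has at most $K$ members. Hence $X$ is covered by $K$ translates of $P-P$. Cutting $2\cB$ into $4^r$ translates of $\cB/2$, we see that $X$ is a union of at most $4^rK$ sets $X'$ with $X'-X'\subset P$. Every point of $S_x(\alpha,t)$ is within distance $1$ of $X\cap2t\DD$, and each $X'\cap2t\DD$ lies in a translate of $P_t$. This gives the covering and the lower bound in (i). The unit squares around the points of $P_t$ lie in $S_x(\beta,\lam t)$, so (\ref{A}) gives the upper bound.

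Let $H_t$ be the linear span of $\{k\in\cB\cap\ZZ^r:|\varphi(k)|\le4t\}$. It increases with $t$, so $[1,T_*]$ splits into at most $r+1$ intervals on which it is constant. Consider one of them, with $H_t=H$. If $H=\{0\}$, it has type $0$. Otherwise, by the second fact, on this interval $|P_t|$ is proportional to the volume of
$$
 Q_t=\{k\in\cB\cap H:|\varphi(k)|\le4t\},
$$
up to a factor depending only on $r$. By John's theorem there is an ellipsoid $\mathcal E$ with $\mathcal E/\sqrt r\subset\cB\cap H\subset\mathcal E$. By the singular value decomposition, there are coordinates $u_1,u_2,\dots$ in $H$ in which $\mathcal E$ is the unit ball and
$$
 \varphi(u)=\omega(\ell_1u_1+\ii\ell_2u_2),\qquad|\omega|=1,\quad\ell_1\ge\ell_2\ge0
$$
(we put $\ell_2=0$ if $\dim H=1$). In these coordinates the volume of $Q_t$ equals $\min\{1,t/\ell_1\}\min\{1,t/\ell_2\}$, up to a factor depending only on $r$. Therefore the parts $t<\ell_2$, $\ell_2\le t<\ell_1$ and $t\ge\ell_1$ of our interval have types $2$, $1$ and $0$ respectively. Since $|\im(\bar\omega\varphi(u))|\le\ell_2$ on $\mathcal E$, (iii) holds as well.
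\end{proof}

\subsection{The small ball estimate for flat vectors}

In this subsection $\xi$ is real. Let $t_1\le t_2\le T_*$ be dyadic. A unit vector $x$ is called {\it $(t_1,t_2)$-flat} if

\smallskip\noindent
(a) there is an admissible $\Theta\subset\{\theta\in\lam t_2\DD:|\im\theta|\le2t_1\}$ with $|Y(\Theta)|\le n/V_x(t_2)$;

\smallskip\noindent
(b) $S_x(\alpha,t_2)$ meets at most $n$ of the strips $\{lt_1\le\im\theta<(l+1)t_1\}$, $l\in\ZZ$.

\smallskip\noindent
The container of a flat vector is long in the imaginary directions. Moving in these directions changes the real part of $By$ through $\im M$, and this produces a gain in probability.

\begin{lemma}\label{flat}
Assume (\ref{nondeg}). With overwhelming probability, for all dyadic $t_1\le t_2\le T_*$, every $(t_1,t_2)$-flat vector $x\in\ker B$ satisfies
$$
 V_x(t_2)\le2\lam^{16}\sigma^{-1}\,V_x(2\alpha,2t_1).
$$
\end{lemma}

\begin{proof}
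{\bf Step 1. Choice of a minor.} Let $x$ be a flat vector violating the bound. Form $J_0\subset[n]$ by keeping each index independently with probability $1/10$. If $\psi_x(\theta)\ge\alpha-1$, then by Chernoff's inequality $\psi_{x_{J_0}}(\theta)^2\ge(\alpha-1)^2/20$ outside an event of probability $e^{-c\alpha^2}$. Take the union bound over such $\theta\in\ZZ[\ii]\cap2T_*\DD$ and use the Lipschitz property. We find $J_0$ with $|J_0|\le n/5$ and $\psi_{x_{J_0}}\ge\alpha/5$ on $t_2\DD\setminus S_x(\alpha,t_2)$.

The matrix $E=\im B$ is non-random. Let $m=\lceil n/4\rceil$. By (\ref{nondeg}) and interlacing, $E$ with the columns in $J_0$ removed has $m$-th singular value at least $\sigma$. By the Cauchy--Binet formula, the squares of its $m\times m$ minors sum to at least $\sigma^{2m}$. So there are sets $I$ of rows and $J$ of columns, with $J\cap J_0=\emptyset$, such that
\begin{equation}\label{minor}
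 |I|=|J|=m,\qquad|\det E_{I,J}|\ge2^{-n}\sigma^m,
\end{equation}
\begin{equation}\label{restr}
 \psi_{x_{J^c}}\ge\alpha/5\quad\mbox{ on }\ t_2\DD\setminus S_x(\alpha,t_2).
\end{equation}

\noindent
{\bf Step 2. Splitting into classes.} Round $V_x(2\alpha,2t_1)$ and $V_x(t_2)$ up to dyadic numbers $V_1$ and $V_2$. Then
\begin{equation}\label{ratio}
 V_2\ge\lam^{16}V_1/\sigma .
\end{equation}
Let $\tau=\eta/(4\lam t_2)$, and let $R$ be the set of real vectors $v$ supported on $J$ with $\|v\|_\infty\le\eta/(8t_1)$. If $\theta\in\Theta$ and $h\in\tau B_\infty^n+\ii R$, then $q(\theta h_j)\le|\re(\theta h_j)|\le\eta/2$ by (a). Hence Lemma~\ref{cont} provides a container $\cW$ with
$$
 x+\tau B_\infty^n+\ii R\subset\cW\quad\mbox{ and }\quad|\cW|\le(4n/V_2)^n .
$$
There are at most $13^n$ choices of $(t_1,t_2,V_1,V_2,I,J,\cW)$. Fix one, and let $\cX$ be the set of all vectors $x$ leading to it. Put $\cU=\cX+\tau B_\infty^n$, so that $\cU+\ii R\subset\cW$.

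\smallskip\noindent
{\bf Step 3. Averaging.} We apply Lemma~\ref{box} with $T=t_2$. Condition on the columns of $B$ indexed by $J$. This fixes $d_j$ for $j\in J$. We may assume that $\prod_{j\in J}d_j\ge e^{-\sqrt n}$, since otherwise $\Omega_0$ fails. Let $v$ be supported on $J$, with $v_j=d_jg_j/(\lam^2t_1)$, where the $g_j$ are new independent standard real Gaussian variables. Then $\pp(v\in R)\ge1/2$. For $v\in R$ we have $\cU\subset(\cU+\ii R)+\ii v$, and therefore
\begin{equation}\label{average}
 \int_{\cU}e^{-t_2^2\|By\|_2^2}\,dy\le2\int_{\cU+\ii R}\E_v\,e^{-t_2^2\|B(y+\ii v)\|_2^2}\,dy .
\end{equation}

Fix $y\in\cU+\ii R$ and $x\in\cX$ with $|y_j-x_j|\le\tau$ for $j\notin J$. Apply (\ref{kernel}) to every row, and take the expectation in $v$ and in the columns outside $J$. By (\ref{char}),
\begin{equation}\label{fourier}
 \E\,e^{-t_2^2\|B(y+\ii v)\|_2^2}\le\Big(\frac C{t_2^2}\Big)^N\mathcal I,\qquad
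 \mathcal I=\int_{\CC^N}e^{-2\|L\theta\|_2^2}\prod_{i=1}^Nw(\theta_i)\,d\theta .
\end{equation}
Here $w={\bf 1}_{t_2\DD}\exp(-p_0\psi_{y_{J^c}}^2)$, and the real linear map $L:\CC^N\to\RR^J$ is given by
$$
 (L\theta)_j=\frac{d_j}{\lam^2t_1}\,\im\sum_{i=1}^N B_{ij}\theta_i .
$$

\noindent
{\bf Step 4. The estimate of $\mathcal I$.} Write $S=S_x(\alpha,t_2)$. By (\ref{restr}), $w\le{\bf 1}_S+e^{-c\alpha^2}{\bf 1}_{t_2\DD}$. In particular, $\int w\le2V_2$. Let $\bar w$ be obtained by averaging $w$ over each square of the grid $t_1\ZZ[\ii]$. By subadditivity, the part of $S$ in one square lies in a translate of $S_x(2\alpha,2t_1)$, so its area is at most $V_1$. Together with (b), this shows that $\bar w(\theta)\le f(\im\theta)$ for a function $f$ on $\RR$ with
$$
 \int_\RR f\le nV_1/t_1+4t_2e^{-c\alpha^2}\le2nV_1/t_1 .
$$
Recall that $d_j\|Be_j\|_2\le\lam$. Thus $\|\theta-\theta'\|_\infty\le2t_1$ implies $\|L(\theta-\theta')\|_2\le2n/\lam\le1$, and then $e^{-2\|L\theta\|_2^2}\le e^2e^{-\|L\theta'\|_2^2}$. Using this on each product of squares in the variables indexed by $I$, we get
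$$
 \mathcal I\le e^2\int_{\CC^N}e^{-\|L\theta\|_2^2}\prod_{i\in I}f(\im\theta_i)\prod_{i\notin I}w(\theta_i)\,d\theta .
$$
Integrate first in $(\re\theta_i)_{i\in I}$. In these variables $L\theta$ is affine, with matrix $\{d_jE_{ij}/(\lam^2t_1)\}_{j\in J,\,i\in I}$. By (\ref{minor}), this Gaussian integral is at most $C^n(\lam^2t_1/\sigma)^m$. Integrating in the remaining variables, we obtain
$$
 \mathcal I\le C^n\,V_2^{N-m}\,(n\lam^2V_1/\sigma)^m .
$$

Now Lemma~\ref{box}, (\ref{average}) and (\ref{fourier}) give
$$
 \pp(\Omega_0,\ \cX\cap\ker B\ne\emptyset)\le
 C^n(\lam^2t_2^2)^n\Big(\frac n{V_2}\Big)^n\Big(\frac{V_2}{t_2^2}\Big)^{n-2}\Big(\frac{n\lam^2V_1}{\sigma V_2}\Big)^m .
$$
By (\ref{ratio}) and $t_2^4\le2^n$, this is at most $\lam^{3n-13m}\le\lam^{-n/4}$. Summing over the classes completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{null}}

Assume that the conclusions of Theorem~\ref{master} and Lemma~\ref{growth} hold, and in the real nondegenerate case also that of Lemma~\ref{flat}. Fix a unit $x\in\ker B$ and $T\in[1,T_*]$. Apply Lemma~\ref{scales} and intersect its intervals with $[1,T]$. There are at most $K_0$ of them and $V_x(1)=\pi$. So it is enough to show that, for each interval with endpoints $t'\le t''$, the ratio $V_x(t'')/V_x(t')$ is at most $n^Kt''/t'$, and at most $n^K/\sigma$ in the nondegenerate case.

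If $t''\le4t'$, this follows from (\ref{A}). Otherwise take dyadic $t_1\in(t',2t']$ and $t_2\in[t''/2,t'')$. By (\ref{A}) it suffices to bound $V_x(t_2)/V_x(t_1)$. If the interval has type $d$, then parts (i) and (ii) of Lemma~\ref{scales} give
\begin{equation}\label{power}
 \lam^{-3}(t_2/t_1)^d\le V_x(t_2)/V_x(t_1)\le\lam^3(t_2/t_1)^d .
\end{equation}
For $d=0$ we are done. For $d=2$, comparison with (\ref{B}) yields $t_2/t_1\le\lam^{10/\nu}\le n^K$, and we are done again. For $d=1$, (\ref{power}) is enough for the first assertion of the theorem. It remains to treat $d=1$ in the nondegenerate case.

\smallskip\noindent
{\bf Case 1. $\xi$ is real.} Let $\omega$ be given by Lemma~\ref{scales}(iii). The vector $\omega x$ lies in $\ker B$, and $S_{\omega x}(u,t)=\bar\omega S_x(u,t)$. We check that $\omega x$ is $(t_1,t_2)$-flat. The set $X=\bar\omega P_{t_2}+\DD/2$ lies in $S_{\omega x}(\beta,5t_2)\cap\{|\im\theta|\le2t_1\}$ and has area $\pi|P_{t_2}|/4\ge V_x(t_2)/(4K_0)$. So Lemma~\ref{sample} gives (a). By parts (i) and (iii), $S_{\omega x}(\alpha,t_2)$ is covered by $K_0$ horizontal strips of width $4t_1$, which gives (b). Lemma~\ref{flat} and (\ref{A}) now yield
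$$
 V_x(t_2)\le2\lam^{16}\sigma^{-1}V_x(2\alpha,2t_1)\le n^K\sigma^{-1}V_x(t_1).
$$

\noindent
{\bf Case 2. $\xi$ is planar.} By (\ref{power}) it suffices to show that $t_2/t_1\le n^K$. Put $K_1=2K_0$ and assume that $t_2\ge K_1t_1$. Let $t$ run over the numbers $2^lK_1t_1\le t_2$, $l=0,1,\dots$. There are at most $2\alpha$ of them. By Lemma~\ref{scales}(ii), $P_t\ne P_{t/K_1}$, so $P$ contains a point with modulus in $(4t/K_1,4t]$. Multiplying it by an integer not exceeding $K_1+1$, we get a point $\theta_t$ with
$$
 4t\le|\theta_t|\le8t\quad\mbox{ and }\quad\psi_x(\theta_t)\le\beta .
$$
Let $\Theta_1$ be given by Lemma~\ref{sample} for $X=S_x(\alpha,t_1)$. Let $\Theta$ consist of $\Theta_1$ and all the $\theta_t$. This set is admissible and lies in $\lam t_2\DD$.

Let $w$ be a difference of two points of $Y(\Theta)$. If $|w|\le1/(8t)$, then (\ref{planar}) gives $32\eta t|w|\le q(\theta_tw)\le2\eta$, that is, $|w|\le1/(16t)$. By induction,
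$$
 |w|\le\frac1{8K_1t_1}\quad\mbox{ implies }\quad|w|\le\frac1{8t_2}.
$$
By the choice of $\Theta_1$ and comparison of areas, a maximal $(8K_1t_1)^{-1}$-separated subset of $Y(\Theta)$ has at most $CK_1^2t_1^2/V_x(t_1)$ points. The discs of radius $1/(8t_2)$ around these points cover $Y(\Theta)$. Using Theorem~\ref{master} and (\ref{power}), we obtain
$$
 \frac{n\,(t_1/t_2)^2}{V_x(t_1)}\ge|Y(\Theta)|\ge\frac{c_1}{\lam^2V_x(t_2)}\ge\frac{c_1\,(t_1/t_2)}{\lam^5V_x(t_1)} .
$$
Hence $t_2/t_1\le n^K$. \qed

\section{Smallest singular values and eigenvalues}\label{sec-eig}

We first translate Theorem~\ref{null} into tail bounds for the two smallest singular values.

\begin{theorem}\label{sing}
Let $\|M\|\le n^a$, $k\in\{1,2\}$ and $\eps\ge e^{-\alpha}$. Then
$$
 \pp\big(s_{n+1-k}(M+\Gamma)\le\eps\big)\le n^K\eps^k .
$$
If $(M,\xi)$ is $\sigma$-nondegenerate, this probability is also at most $(n/\sigma)^K\eps^{2k}$.
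\end{theorem}

\begin{proof}
We may assume that $T=1/(\eps\sqrt n)\ge1$. Let $Z=M+\Gamma$. If $s_{n+1-k}(Z)\le\eps$, there is a $k$-dimensional subspace of $\CC^n$ on which $\|u^{\top}Z\|_2\le\eps\|u\|_2$. Write a basis of it as an $n\times k$ matrix, and choose a $k\times k$ minor of maximal modulus, with set of rows $I$. By Cramer's rule, for each $i\in I$ the subspace contains a vector $u$ with $u_I=e_i$ and $\|u\|_\infty\le1$. Consequently, every unit vector $x$ annihilated by the rows of $Z$ outside $I$ satisfies
\begin{equation}\label{rows}
 |(Zx)_i|\le\eps\sqrt n=1/T\quad\mbox{ for all }i\in I .
\end{equation}
Fix $I$, condition on the rows outside $I$, and choose such an $x$ as a measurable function of these rows. By Lemma~\ref{esseen} and independence, (\ref{rows}) has conditional probability at most $(CV_x(T)/T^2)^k$. Apply Theorem~\ref{null} to $n-2$ rows outside $I$ and sum over the choices of $I$. The exceptional events contribute at most $Cn^2e^{-p\sqrt n}\le\eps^4$.
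\end{proof}

The next lemma is a local variant of a lemma from \cite{SSZ}. It requires no information on the condition numbers of the other eigenvalues.

\begin{lemma}\label{disc}
Let $\mu$ be an eigenvalue of an $n\times n$ matrix $Z$, $n\ge6$, with $g(\mu)\ge\delta$, where $0<\delta\le1$. Then $\mu+\DD$ contains a disc of radius $\delta/(4n^2)$ on which $s_n(Z-z)\le1/\kappa(\mu)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $\mu$, and take unit vectors $u,v$ with $|u^*\Pi v|=\kappa(\mu)$. Write $\det(z-Z)=(z-\mu)\chi(z)$. Then
$$
 u^*(z-Z)^{-1}v=\frac{f(z)}{(z-\mu)\chi(z)},
$$
where $f$ is a polynomial of degree less than $n$. Taking the residue at $\mu$ gives $|f(\mu)|=\kappa(\mu)|\chi(\mu)|$. Let $\rho=\delta/n$ and $\Delta=\mu+\rho\DD$. On $\Delta$ we have $|\chi|\le e|\chi(\mu)|$ and, by Bernstein's inequality, $|f'|\le(n/\rho)\max_\Delta|f|$. So $|f|\ge|f(\mu)|/2$ at all points of $\Delta$ within $\rho/(2n)$ of a point where $|f|$ is maximal. These points fill a set containing a disc of radius $\rho/(4n)$. For $z\ne\mu$ in this disc, $\|(z-Z)^{-1}\|\ge\kappa(\mu)/(2e\rho)\ge\kappa(\mu)$. For $z=\mu$ the claim is trivial.
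\end{proof}

\noindent
{\bf Proof of Theorem~\ref{main}.}
It is enough to obtain the bound $n^Kt^{1/K}$ for $e^{-\alpha/2}\le t\le1/n$. Larger $t$ are trivial. Smaller $t$ follow by monotonicity, since $n^Ke^{-\alpha/(2K)}\le\exp(-n^{1/11})$. Let $Z=M+\Gamma$. All points $z$ below satisfy $|z|\le n^a+1$, so Theorem~\ref{sing} applies to $M-z$ with $a+1$ in place of $a$. Let $K_2\ge1$ be the corresponding exponent.

We first locate the degenerate values of $z$. Let $y_0$ minimize the function $\rho(y)=s_{\lceil n/2\rceil}(\im M-y)$ on $\RR$. The inequality $s_{2j-1}(X-X')\le s_j(X)+s_j(X')$ gives
$$
 |y-y_0|\le\rho(y)+\rho(y_0)\le2\rho(y).
$$
Thus, for $\delta\le1$, the pair $(M-z,\xi)$ is $\delta$-nondegenerate whenever $|\im z-y_0|\ge2\delta$.

If $z+r\DD$ contains two eigenvalues of $Z$, counted with multiplicity, then $s_n(Z-z)s_{n-1}(Z-z)\le r^2$ by Weyl's inequality. Then $s_n(Z-z)\le r^{4/3}$ or $s_{n-1}(Z-z)\le r^{2/3}$. By Theorem~\ref{sing}, for $r\ge t$ this has probability at most
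\begin{equation}\label{two}
 2n^{K_2}r^{4/3}\ \mbox{ for every }z,\qquad 2(n/\delta)^{K_2}r^{8/3}\ \mbox{ if }|\im z-y_0|\ge2\delta .
\end{equation}

Take $\delta=t^{1/(3K_2)}$, so that $t\le\delta\le1/5$. Suppose that $|\mu|\le n^a$ and $g(\mu)\le t$. If $|\im\mu-y_0|\le3\delta$, then two eigenvalues lie in one of $Cn^a/\delta$ fixed discs of radius $5\delta$ centered on the line $\im z=y_0$. Otherwise two eigenvalues lie in one of $Cn^{2a}/t^2$ fixed discs of radius $2t$ whose centers satisfy $|\im z-y_0|\ge2\delta$. By (\ref{two}),
\begin{equation}\label{gapbound}
 \pp\big(\exists\mu:\ |\mu|\le n^a,\ g(\mu)\le t\big)\le Cn^{K_2+2a}\big(\delta^{1/3}+\delta^{-K_2}t^{2/3}\big)\le n^Kt^{1/K}.
\end{equation}
The final bound in (\ref{gapbound}) is trivially true for $t>1/n$ as well.

Suppose now that $|\mu|\le n^a$, $g(\mu)\ge t^{1/3}$ and $\kappa(\mu)\ge1/t$. By Lemma~\ref{disc}, $s_n(Z-z)\le t$ at some point $z$ of the grid $(t^{1/3}/(4n^2))\ZZ[\ii]$ with $|z|\le n^a+1$. There are at most $Cn^{2a+4}t^{-2/3}$ such points. By Theorem~\ref{sing}, this event has probability at most $n^Kt^{1/3}$. Adding (\ref{gapbound}) with $t^{1/3}$ in place of $t$ completes the proof. \qed

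\bigskip\noindent
{\bf Proof of Theorem~\ref{shatter}.}
Let $Z=M/\gamma+\Gamma$ and $a'=a+(b+3)/p$. Since $\E\|\Gamma\|^p\le n^2\E|\xi|^p$, we have $\|Z\|\le n^{a'}$ with probability at least $1-n^{-b}/2$. On this event all eigenvalues of $Z$ lie in $n^{a'}\DD$. Apply Theorem~\ref{main} with $a'$, with its exponent $K$, and with $t=n^{-K(K+b+1)}$. With probability at least $1-n^{-b}$, every eigenvalue of $Z$ then has $g(\mu)>t$ and $\kappa(\mu)<1/t$. Hence $\gap(\gamma Z)\ge n^{-a}t$. Let the columns of $W$ be unit eigenvectors of $Z$. The rows of $W^{-1}$ have Euclidean norms $\kappa(\mu)$, so
$$
 \kappa_V(\gamma Z)\le\|W\|_{HS}\|W^{-1}\|_{HS}\le n/t .
$$
Since $\gamma Z=M+\gamma\Gamma$, the theorem follows. \qed

\end{document}
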